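\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\mcF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\rtop}{r_{\mathrm{top}}}
\newcommand{\rmeas}{r_{\mathrm{meas}}}

\begin{document}

\title[Bias implies low rank in every characteristic]{Bias implies low rank in every characteristic, with polynomial bounds}
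\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k=\mF_q$ be a finite field, and let $P:k^n\to k$ be a polynomial of degree $d$ whose bias is at least $q^{-s}$.

We show that, up to a polynomial of constant trace, $P$ is a sum of $O_d(s^{O_d(1)})$ products of polynomials of lower degree. The bound does not depend on $k$ or $n$, and nothing is assumed about the characteristic. If $q$ is prime or $q>(d-1)^2$, this bounds the rank of $P$ itself. Kazhdan and Ziegler expected such a bound to hold uniformly in the field. For $q=(d-1)^2$ there is no such bound.

Over a prime field, including $\mF_2$, we show that $P$ is a function of $(2^{d-1}(s+4))^{d-1}$ polynomials of lower degree. This replaces the Ackermann type bound in the theorem of Kaufman and Lovett by a polynomial one.

The proofs use neither regularization nor multilinear forms. They rest on an equidistribution theorem that holds simultaneously on all cosets of a random subspace, and on the divided powers of the leading form of $P$.
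\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k=\mF_q$, where $q=p^l$ and $p$ is prime, and let $V=k^n$. We regard polynomials as functions $V\to k$. Every function has a unique {\em reduced} representative, in which all exponents are $<q$, and its degree is the degree of this representative. We write $\tr:k\to\mF_p$ for the trace and put $\psi(a)=e^{2\pi i\tr(a)/p}$.

\begin{definition}[Bias]
For $P:V\to k$ we put $b(P)=|V|^{-1}\big|\sum_{x\in V}\psi(P(x))\big|$.
\end{definition}

\begin{definition}[Rank]\label{rank}
Let $P$ have degree $d\geq 2$. A {\em $d$-product} is a product $QR$ of two polynomials of positive degree with $\deg Q+\deg R\leq d$.

a) The {\em rank} $r(P)$ is the least number of $d$-products whose sum differs from $P$ by a constant.

b) The {\em top rank} $\rtop(P)$ is the least number of $d$-products whose sum differs from $P$ by a polynomial of degree $<d$.

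c) The {\em measurable rank} $\rmeas(P)$ is the least $c$ for which $P=\Gamma(G_1,\dots,G_c)$, with polynomials $G_i$ of degree $<d$ and some function $\Gamma:k^c\to k$.
\end{definition}

Clearly $\rtop(P)\leq r(P)$ and $\rmeas(P)\leq 2\rtop(P)+1$. When $q>d$, the top rank is the Schmidt rank (or strength) of the leading form of $P$.

From now on $d\geq 2$ and $s\geq 1$ are integers. We prove two theorems.

\begin{theorem}\label{main}
There is a constant $C=C(d)$ with the following property. Let $k$ be any finite field, and let $P:V\to k$ be a polynomial of degree $d$ with $b(P)\geq q^{-s}$.

a) $P$ is the sum of at most $Cs^{d^{2d}}$ $d$-products and of a polynomial $Z$ for which $\tr Z$ is constant.

b) If $q$ is prime or $q>(d-1)^2$, then $r(P)\leq Cs^{d^{2d}}$.
\end{theorem}

\begin{theorem}\label{prime}
Let $k=\mF_p$ be any prime field, and let $P:V\to k$ have degree $d$.

a) If $b(P)\geq p^{-s}$, then $\rmeas(P)\leq \big(2^{d-1}(s+4)\big)^{d-1}$.

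b) We always have $\rtop(P)\leq 2\big(d^2\rmeas(P)\big)^{d-1}$.

In particular, $b(P)\geq p^{-s}$ implies $\rtop(P)=O_d(s^{(d-1)^2})$.
\end{theorem}

\begin{remark}[Large characteristic]
For $p>d$, Green and Tao \cite{gt} showed that biased polynomials have bounded rank, and Bhowmick and Lovett \cite{bl} made the bound independent of the field. In this range the leading form of $P$ can be recovered from its polarization, so the problem becomes one about tensors. For tensors, polynomial bounds were found by Janzer \cite{janzer} and Mili\'cevi\'c \cite{mi}. They were improved by Cohen and Moshkovitz \cite{cm} and by Moshkovitz and Zhu \cite{mz}, and Chen and Ye \cite{cy} recently obtained a linear bound. So for $p>d$ our bounds are weaker, as functions of $s$, than the known ones.
\end{remark}

\begin{remark}[Small characteristic]
The new case is $p\leq d$. Here the polarization does not control the rank. For example, the elementary symmetric quartic over $\mF_2$ has unbounded rank, while its polarization has bounded rank \cite{gt,lms}. For this reason the results of \cite{kz2} are stated in terms of the rank of the polarization.

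For a fixed prime field, Kaufman and Lovett \cite{kl} bounded $\rmeas(P)$ in terms of $p,d,s$. Their proof uses a regularity lemma and gives a bound of Ackermann type. Explicit bounds for $d=3,4$ are due to Haramaty and Shpilka \cite{hs}. As far as we know, no better bound was available for general $d$, even over $\mF_2$. We do not know whether the rank is linear in $s$ when $p\leq d$.
\end{remark}

\begin{remark}[Uniformity in the field]
The implication from bias to rank is the first key ingredient in the work of Kazhdan and Ziegler on extending functions from high rank varieties \cite[Theorem 2.9]{kz}. It is the source of the hypothesis $p>d$ in their field-independent results, and they expected that this hypothesis could be removed \cite[Remark 2.10]{kz}. Theorem \ref{main}~b) confirms this outside a finite set of non-prime fields, and part a) gives a statement valid for all fields. Theorem \ref{prime}~b) is a polynomial form of the comparison of ranks discussed in \cite[Remark 2.8]{kz}.

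Some fields do have to be excluded from Theorem \ref{main}~b). Let $q=q_0^2$ and $d=q_0+1$, so that $q=(d-1)^2$. Choose $\theta\neq 0$ with $\theta^{q_0}=-\theta$, and put $P=\theta\sum_{j=1}^n x_j^{d}$. Then $\tr P=0$, so $b(P)=1$. On the other hand $d<q$, so a decomposition as in Definition \ref{rank} is an identity of formal polynomials. The gradient of $P$ vanishes over $\bar k$ only at the origin, and therefore $\rtop(P)\geq n/2$.
\end{remark}

We record two consequences. We may and do take $C(d)$ to be non-decreasing in $d$.

\begin{corollary}[Counting points]\label{count}
Assume that $q$ is prime or $q>(d-1)^2$. Let $P_1,\dots,P_L$ have degree $\leq d$, and suppose that each of their non-trivial linear combinations has degree $\geq 2$ and rank $>Cs^{d^{2d}}$. Then every fiber $X$ of $(P_1,\dots,P_L):V\to k^L$ satisfies $\big||X|/|V|-q^{-L}\big|<q^{-s}$.
\end{corollary}

\begin{corollary}[Approximation implies computation]\label{approx}
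Let $k=\mF_p$, and let $P$ have degree $d$. Suppose that $P$ agrees with a function of $c$ polynomials of degree $<d$ on a set of density at least $p^{-1}+p^{-s}$. Then $\rmeas(P)\leq 1+\big(2^{d-1}(s+c+4)\big)^{d-1}$.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and key ingredients}

The symbol $\mE$ stands for the average over a finite set. For $f:V\to\mC$ we write $\mE f=\mE_{x\in V}f(x)$ and $\|f\|_\infty=\max_x|f(x)|$. For $h\in V$ we put
\[
\partial_hf(x)=f(x)\overline{f(x+h)}.
\]
Given $\bar h=(h_1,\dots,h_D)\in V^D$ and $t\in k^D$, we put $t\cdot\bar h=\sum_i t_ih_i$ and
\[
M_{\bar h}f(x)=\mE_{t\in k^D}f(x+t\cdot\bar h).
\]
Thus $M_{\bar h}f(x)$ is the average of $f$ over the coset through $x$ of the span of $\bar h$.

\begin{definition}[Phase]
A function $f:V\to\mC$ with $|f|=1$ is a {\em phase of degree $\leq 0$} if it is constant. For $e\geq 1$ it is a {\em phase of degree $\leq e$} if every $\partial_hf$ is a phase of degree $\leq e-1$.
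\end{definition}

If $\deg P\leq e$, then $\psi(P)$ is a phase of degree $\leq e$. Our first ingredient says that a phase has nearly the same average on {\em every} coset of a random subspace of small dimension.

\begin{theorem}[Equidistribution on all cosets]\label{cosets}
Let $D\geq e\geq 1$, and let $f$ be a phase of degree $\leq e$. Then
\[
\mE_{\bar h\in V^D}\,\|M_{\bar h}f-\mE f\|_\infty\leq 4\,q^{-(D-e+1)/2^{e-1}}.
\]
\end{theorem}

\begin{remark}
With the $L^2$ norm in place of the $L^\infty$ norm, an estimate of this kind holds for every bounded function. It shows that a biased polynomial is determined by a few derivatives at most points. This is the lemma of Bogdanov and Viola \cite{bv}; sampling along a subspace is used in \cite{bl}. In \cite{gt,kl,bl} regularization is needed to pass from most points to all points. Theorem \ref{cosets} removes that step.
\end{remark}

Our second ingredient is an algebraic invariant that controls the rank in small characteristic. For a finite field $K$ of characteristic $p$, we call
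\[
A=K[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)
\]
a {\em truncated algebra}. It is graded, and linear changes of coordinates act on it. Its homogeneous elements are called {\em forms}. Its maximal ideal $\fm$ consists of the nilpotent elements, and $G^p=0$ for all $G\in\fm$. For a form $\omega$ of degree $\geq 2$, we let $\str(\omega)$ be the least $r$ such that $\omega=\sum_{i=1}^rG_iH_i$ with forms $G_i,H_i$ of positive degree.

When $K=\mF_p$, the algebra $A$ is the associated graded of the algebra of functions $\mF_p^n\to\mF_p$, filtered by degree. A polynomial $P$ of degree $d$ then has a {\em leading form} $\omega\in A$, and $\rtop(P)=\str(\omega)$.

\begin{definition}[Divided powers and index]
Put $E(z)=\sum_{j<p}z^j/j!$. For $\omega=\sum_uc_ux^u\in\fm$ we define $\gamma_m(\omega)\in A$ by
\[
\Exp(t\omega):=\prod_uE(tc_ux^u)=\sum_{m\geq 0}\gamma_m(\omega)t^m .
\]
If $\omega$ is a form of degree $e\geq 2$, then $\gamma_m(\omega)$ is a form of degree $em$. The {\em index} $\nu(\omega)$ is the largest $m$ with $\gamma_m(\omega)\neq 0$.
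\end{definition}

The next lemma collects standard properties of divided powers.

\begin{lemma}\label{dp}
a) For $\omega,\omega'\in\fm$ and $a\in A$ we have
\[
\Exp(t(\omega+\omega'))=\Exp(t\omega)\Exp(t\omega'),\qquad \gamma_m(a\omega)=a^m\gamma_m(\omega).
\]

b) If $\omega=\sum_iG_iH_i$ with $G_i,H_i\in\fm$, then $\Exp(t\omega)=\prod_iE(tG_iH_i)$. Hence the maps $\gamma_m$, restricted to $\fm^2$, commute with all ring homomorphisms between truncated algebras.
\end{lemma}

\begin{proof}
Let $W$ be the ring of integers of the unramified extension of $\mQ_p$ with residue field $K$. Let $\tilde\omega\in W[x]/(x_1^p,\dots,x_n^p)$ be any lift of $\omega$ with no constant term. The $p$-th power of each non-constant monomial is zero. So after inverting $p$, the product defining $\Exp(t\tilde\omega)$ equals $\sum_m\tilde\omega^mt^m/m!$. It follows that $\tilde\omega^m/m!$ has coefficients in $W$ and reduces to $\gamma_m(\omega)$. This gives a).

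For $G,H\in\fm$, the element $\gamma_m(GH)=G^m\gamma_m(H)$ vanishes when $m\geq p$ and equals $(GH)^m/m!$ when $m<p$. Together with a), this gives the formula in b). The last assertion follows, because a ring homomorphism sends nilpotent elements to nilpotent elements.
\end{proof}

In particular $\nu(\omega)\leq(p-1)\str(\omega)$. We will prove the following two estimates in Section \ref{sec-prime}.

\begin{proposition}[Measurable rank bounds the index]\label{index}
Let $F:\mF_p^n\to\mF_p$ have degree $e\geq 2$ and leading form $\omega$. If $F$ is a function of $c$ polynomials of degree $<e$, then
\[
\nu(\omega)\leq(e-1)(p-1)c.
\]
\end{proposition}

\begin{proposition}[The index bounds the rank]\label{strength}
Let $\omega$ be a form of degree $e\geq 2$ in a truncated algebra, and put $N=\lceil e\nu(\omega)/(p-1)\rceil$. Then
\[
\str(\omega)\leq 2(N+1)^{e-1}.
\]
\end{proposition}

\begin{remark}
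The proof of Proposition \ref{index} is a $p$-adic divisibility argument of the kind introduced by Ax \cite{ax} and McEliece \cite{mc}. Divided powers also appear, as symmetric powers of multilinear forms, in the work of Tao and Ziegler on the inverse theorem in low characteristic \cite{tz}. In Proposition \ref{strength} we solve a minimal equation satisfied by $\omega$ for its top component, in the spirit of \cite{bde}. For $e=2$ this is the Schur complement formula.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounding the measurable rank}

This section contains the proofs of Theorem \ref{cosets} and Theorem \ref{prime}~a).

The plan is as follows. A character that is non-trivial on a subspace has average zero on all of its cosets, which settles the case of degree one. For a phase $f$ of higher degree, we expand $|M_{\bar h}f-\mE f|^2$ and express each term through the derivatives $\partial_hf$. These expressions are exact identities, so the induction can be run in the $L^\infty$ norm. Finally, if $\mE f$ is large, we read off $f(x)$ from the average of the $\partial_hf(x)$ over a good subspace.

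\subsection*{Averaging over a random subspace}

\begin{proof}[Proof of Theorem \ref{cosets}]
We use induction on $e$. If $e=1$, then $f=f(0)\psi(\lambda)$ for a $k$-linear form $\lambda$. There is nothing to prove if $\lambda=0$. Otherwise $\mE f=0$, and $M_{\bar h}f$ vanishes identically unless $\lambda(h_i)=0$ for all $i$. That event has probability $q^{-D}$.

Let $e\geq 2$, and put $\beta=\mE f$ and $\eta=4q^{-(D-e+1)/2^{e-2}}$. For $g:V\to\mC$ write
\[
\delta_{\bar h}(g)=\|M_{\bar h}g-\mE g\|_\infty .
\]
Let $\bar h'\in V^{D-1}$ be obtained from $\bar h$ by omitting one vector $h_i$. Then $M_{\bar h}=M_{h_i}M_{\bar h'}$. The operator $M_{h_i}$ fixes constants and does not increase the $L^\infty$ norm, so
\begin{equation}\label{omit}
\delta_{\bar h}(g)\leq\delta_{\bar h'}(g).
\end{equation}
By the induction hypothesis,
\begin{equation}\label{ind}
\mE_{\bar h'\in V^{D-1}}\,\delta_{\bar h'}(\partial_hf)\leq\eta\qquad\text{for every }h\in V.
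\end{equation}
We estimate the terms on the right of the pointwise identity
\begin{equation}\label{expand}
|M_{\bar h}f-\beta|^2=|M_{\bar h}f|^2-|\beta|^2-2\operatorname{Re}\big(\overline\beta\,(M_{\bar h}f-\beta)\big).
\end{equation}

First, $\overline\beta f=\mE_{h\in V}\partial_hf$ and $|\beta|^2=\mE_{h\in V}\mE\,\partial_hf$. Therefore
\[
\overline\beta\,(M_{\bar h}f-\beta)=\mE_{h\in V}\big(M_{\bar h}\partial_hf-\mE\,\partial_hf\big).
\]
By \eqref{omit} and \eqref{ind},
\begin{equation}\label{cross}
\mE_{\bar h}\,\|\overline\beta\,(M_{\bar h}f-\beta)\|_\infty\leq\eta .
\end{equation}

Second, $|M_{\bar h}f|^2=\mE_{t\in k^D}M_{\bar h}(\partial_{t\cdot\bar h}f)$. Therefore
\[
\|M_{\bar h}f\|_\infty^2\leq\mE_{t\in k^D}\Big(\operatorname{Re}\mE\,\partial_{t\cdot\bar h}f+\delta_{\bar h}(\partial_{t\cdot\bar h}f)\Big).
\]
For $t=0$ the bracket equals $1$. For $t\neq 0$, choose $i$ with $t_i\neq 0$ and obtain $\bar h'$ by omitting $h_i$. When $\bar h$ is uniform, the pair $(t\cdot\bar h,\bar h')$ is uniform in $V\times V^{D-1}$. By \eqref{omit} and \eqref{ind}, the average of the bracket over $\bar h$ is then at most $|\beta|^2+\eta$. Hence
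\begin{equation}\label{square}
\mE_{\bar h}\,\|M_{\bar h}f\|_\infty^2\leq q^{-D}+|\beta|^2+\eta .
\end{equation}

Combining \eqref{expand}, \eqref{cross} and \eqref{square}, we get
\[
\mE_{\bar h}\,\delta_{\bar h}(f)^2\leq q^{-D}+3\eta\leq 4\eta .
\]
By the Cauchy--Schwarz inequality $\mE_{\bar h}\,\delta_{\bar h}(f)\leq 2\sqrt\eta$, which is the required bound.
\end{proof}

\subsection*{Recovering a polynomial from its derivatives}

Write $\Delta_hP(x)=P(x+h)-P(x)$.

\begin{proposition}\label{recover}
Let $k$ be any finite field, and let $P:V\to k$ have degree $\leq d$ and bias $\geq q^{-s}$. Then there is a subspace $H\subset V$ of dimension at most $2^{d-1}(s+2)+d$ with the following properties.

a) If $x,x'\in V$ and $\tr\Delta_hP(x)=\tr\Delta_hP(x')$ for all $h\in H$, then $\tr P(x)=\tr P(x')$.

b) The $k$-span of the polynomials $\Delta_hP$, $h\in H$, has dimension at most
\[
c(d,s):=\big(2^{d-1}(s+4)\big)^{d-1}.
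\]
\end{proposition}

\begin{proof}
Put $f=\psi(P)$, $\beta=\mE f$ and $D=2^{d-1}(s+2)+d$. By Theorem \ref{cosets} there is $\bar h\in V^D$ with
\[
\|M_{\bar h}f-\beta\|_\infty<4q^{-s-2}\leq 2|\beta|/p .
\]
Let $H$ be the span of $\bar h$. For every $x\in V$ we have
\[
\mE_{h\in H}\,\psi(\Delta_hP(x))=\overline{f(x)}\,M_{\bar h}f(x),
\]
and this number is at distance less than $2|\beta|/p$ from $\overline{f(x)}\beta$. If $x,x'$ are as in a), it follows that $|f(x)-f(x')|<4/p$. Distinct $p$-th roots of unity are at distance at least $2\sin(\pi/p)\geq 4/p$. So $f(x)=f(x')$, which proves a).

To prove b), expand
\[
P(x+t\cdot\bar h)-P(x)=\sum_{1\leq|\alpha|\leq d}t^\alpha P_\alpha(x),\qquad\deg P_\alpha\leq d-|\alpha| .
\]
The $P_\alpha$ with $|\alpha|=d$ are constants. So the span has dimension at most $\binom{D+d-1}{d-1}\leq(D+1)^{d-1}\leq c(d,s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}~a)]
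Over $\mF_p$ the trace is the identity. By Proposition \ref{recover}, $P$ is a function of any basis of the span of the $\Delta_hP$, $h\in H$. Such a basis consists of at most $c(d,s)$ polynomials of degree $<d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{approx}]
Let $\Gamma(\bar G)=\Gamma(G_1,\dots,G_c)$ be the approximating function. The density of the set where it agrees with $P$ is $p^{-1}\sum_{a\in\mF_p}\mE\,\psi(aP-a\Gamma(\bar G))$. So $|\mE\,\psi(aP-a\Gamma(\bar G))|\geq p^{-s}$ for some $a\neq 0$. Expand $\psi(-a\Gamma)$ in the $p^c$ characters of $\mF_p^c$. This gives a linear combination $G$ of the $G_i$ with $b(aP+G)\geq p^{-s-c}$. Now apply Theorem \ref{prime}~a) to $aP+G$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounding the rank -- prime field case}\label{sec-prime}

Here we prove Propositions \ref{index} and \ref{strength}, and deduce Theorem \ref{prime}~b).

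The function $\Gamma$ produced in the previous section may have large degree, so it does not directly give a decomposition into $d$-products. We therefore view $\psi(F)$ as a $p$-adic function and expand it in monomials. The divided powers of the leading form of $F$ are the leading digits of the coefficients. If $F$ is a function of few polynomials of lower degree, the coefficients in high degree are too divisible for these digits to be non-zero. The first vanishing divided power is then an equation from which the leading form can be recovered.

\subsection*{A divisibility argument}

\begin{proof}[Proof of Proposition \ref{index}]
Let $\zeta$ be a primitive $p$-th root of unity over $\mQ_p$, and put $\pi=\zeta-1$. Let $v$ be the valuation of $\mQ_p(\zeta)$ with $v(\pi)=1$, so that $v(p)=p-1$.

Identify $\mF_p$ with the set $T$ of roots of $x^p-x$ in $\mZ_p$. Every function $g:T^n\to\mQ_p(\zeta)$ is uniquely a polynomial in which all exponents are $<p$. We denote its coefficients by $[g]_u$. The elements of $T$ are distinct modulo $p$. So by Lagrange interpolation, if $g$ takes values in $\mZ_p$, then all $[g]_u$ lie in $\mZ_p$.

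Let $G:\mF_p^n\to\mF_p$ have degree $\leq e'$, where $e'\geq 1$, and lift it to $\tilde G\in\mZ_p[x]$ of degree $\leq e'$. On $T^n$ we have the convergent expansion
\begin{equation}\label{binomial}
\zeta^G=(1+\pi)^{\tilde G}=\sum_{j\geq 0}\pi^j\binom{\tilde G}{j}.
\end{equation}
The function $\binom{\tilde G}{j}$ takes values in $\mZ_p$, so its coefficients lie in $\mZ_p$. They vanish for $|u|>je'$, because the relations $x_i^p=x_i$ only lower degrees. Hence
\begin{equation}\label{divisible}
v\big([\zeta^G]_u\big)\geq|u|/e' .
\end{equation}

Put $m=\nu(\omega)$, and choose a monomial $x^u$ that occurs in $\gamma_m(\omega)$. Then $|u|=em$. Apply \eqref{binomial} to $G=F$, and let $\tilde\omega$ be the part of degree $e$ of the lift $\tilde F$. The terms with $j<m$ do not contribute to $[\zeta^F]_u$, and the terms with $j>m$ contribute a multiple of $\pi^{m+1}$. After reduction by $x_i^p=x_i$, the part of degree $em$ of $\binom{\tilde F}{m}$ is $\tilde\omega^m/m!$ modulo $(x_1^p,\dots,x_n^p)$. By the proof of Lemma \ref{dp}, this reduces modulo $p$ to $\gamma_m(\omega)$. Therefore
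\begin{equation}\label{exact}
v\big([\zeta^F]_u\big)=m .
\end{equation}

Now write $F=\Gamma(G_1,\dots,G_c)$ with $\deg G_i\leq e-1$. Fourier inversion on $\mF_p^c$ gives
\[
p^c\zeta^F=\sum_{a\in\mF_p^c}w_a\,\zeta^{a_1G_1+\dots+a_cG_c},\qquad w_a=\sum_{y\in\mF_p^c}\zeta^{\Gamma(y)-a\cdot y}\in\mZ[\zeta].
\]
We compare the coefficients of $x^u$, using \eqref{exact} on the left and \eqref{divisible} on the right. This gives
\[
(p-1)c+m\geq\frac{em}{e-1},
\]
that is, $m\leq(e-1)(p-1)c$.
\end{proof}

\subsection*{Constructing the decomposition}

The following standard lemma makes our bounds independent of $p$.

\begin{lemma}\label{few}
Let $g$ be a non-zero form of degree $M$ in a truncated algebra. After a linear change of coordinates, $g$ contains a monomial in the first $\lceil M/(p-1)\rceil$ variables.
\end{lemma}

\begin{proof}
Among all coordinate systems and all monomials $x^u$ with non-zero coefficient $c_u$ in $g$, choose one with $u$ lexicographically largest. Suppose that $u_i<p-1$ and $u_j>0$ for some $i<j$. Substitute $x_j+tx_i$ for $x_j$. The coefficient of $x^ux_i/x_j$ becomes a polynomial in $t$ of degree $<p$, whose linear term $u_jc_ut$ is non-zero. So this coefficient is non-zero for some $t\in\mF_p$, contrary to the choice of $u$. Hence $u$ has the form $(p-1,\dots,p-1,a,0,\dots,0)$.
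\end{proof}

\begin{proof}[Proof of Proposition \ref{strength}]
We may assume that $\omega\neq 0$, so that $m=\nu(\omega)\geq 1$. By Lemma \ref{dp}~b) and Lemma \ref{few}, we can choose coordinates in which $\gamma_m(\omega)$ contains a monomial $y^u$ in the variables $y=(x_1,\dots,x_N)$. Call its coefficient $\kappa\neq 0$, and denote the other variables by $z$. Write
\[
\omega=\omega_0(z)+\omega',\qquad\omega'=\sum_{1\leq|\alpha|\leq e}y^\alpha\omega_\alpha(z),
\]
where $\omega_\alpha$ is a form of degree $e-|\alpha|$. By Lemma \ref{dp}~a),
\[
0=\gamma_{m+1}(\omega)=\sum_{j=0}^{m+1}\gamma_j(\omega_0)\,\gamma_{m+1-j}(\omega').
\]

Take the coefficient of $y^u$ in this identity. Since $|u|=em$, it is a form of degree $e$ in $z$. Thus only $j=0$ and $j=1$ contribute. The forms $\omega$ and $\omega'$ agree at $z=0$, so the term $j=1$ contributes $\kappa\,\omega_0$. For the term $j=0$ we use
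\[
\Exp(t\omega')=\prod_{\alpha\neq 0}E(ty^\alpha\omega_\alpha).
\]
It shows that the contribution is a linear combination of products of the $\omega_\alpha$ with $\alpha\neq 0$. Each of these products has degree $e$, so it has a factor of positive degree. Hence $\omega_0$ lies in the ideal generated by the $\omega_\alpha$ with $0<|\alpha|<e$.

It follows that $\omega$ lies in the ideal generated by these forms and $x_1,\dots,x_N$. All the generators have degree between $1$ and $e-1$. Therefore
\[
\str(\omega)\leq N+\binom{N+e-1}{e-1}\leq 2(N+1)^{e-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}~b)]
Let $c=\rmeas(P)\geq 1$, and let $\omega$ be the leading form of $P$. By Proposition \ref{index}, the number $N$ of Proposition \ref{strength} is at most $d(d-1)c$. So $N+1\leq d^2c$, and $\rtop(P)=\str(\omega)\leq 2(d^2c)^{d-1}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
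\section{Bounding the rank -- general finite field case}

We now turn to Theorem \ref{main}.

The argument runs as follows. We regard $\tr P$ as a polynomial on the $\mF_p$-vector space $V$. The previous sections bound the index of its leading form, but the bound is proportional to $l=[k:\mF_p]$. We remove this factor by finding about $l/2d$ Frobenius conjugates of the relevant part of the leading form, in disjoint sets of variables. We can then subtract a few $d$-products from $P$, so that the degree of $\tr P$ drops while the bias stays large. At most $d-1$ such steps make the trace constant.

\subsection*{Types of monomials}

Let $\mcF_e$ be the $k$-span of the polynomials $V\to\mF_p$ whose degree over $\mF_p$ is at most $e$. These spaces filter the algebra of all functions $V\to k$. The associated graded algebra $A$ is a truncated algebra over $k$ in $ln$ variables. The functions $x_j^{p^i}$, for $0\leq i<l$ and $1\leq j\leq n$, form a basis of the space of additive maps $V\to k$. So their classes $x_{ij}$ are coordinates for $A$. We regard the index $i$ as a residue modulo $l$.

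Let $x^u$ be a reduced monomial, and write $u_j=\sum_{i=0}^{l-1}u_{ij}p^i$ in base $p$. We identify $x^u$ with its class $\prod_{i,j}x_{ij}^{u_{ij}}\in A$. This is a bijection between the reduced monomials and the monomial basis of $A$.

\begin{definition}[Type]
The {\em type} of $x^u$ is $\tau=(\tau_0,\dots,\tau_{l-1})$, where $\tau_i=\sum_ju_{ij}$. We put
\[
|\tau|=\sum_i\tau_i,\qquad\deg\tau=\sum_i\tau_ip^i .
\]
We call $\tau$ {\em small} if $\deg\tau\leq d$.
\end{definition}

A monomial of type $\tau$ has degree $\deg\tau$ as a polynomial over $k$, and degree $|\tau|$ as an element of $A$. The reduced monomials with $|\tau|\leq e$ form a basis of $\mcF_e$. A small type has $|\tau|\leq d$ and is supported in $\{0,\dots,d-1\}$. In particular there are only $O_d(1)$ small types.

The algebra $A$ is graded by type, and we write $\Omega_\tau$ for the components of $\Omega\in A$. The group $\Gal(k/\mF_p)$ acts on functions through their values, and it preserves each $\mcF_e$. So it acts on $A$ by ring automorphisms. The Frobenius element $\sigma$ sends $x_{ij}$ to $x_{i+1,j}$, and thus rotates types.

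\subsection*{Lowering the degree of the trace}

In this subsection $P:V\to k$ has degree $\leq d$ and bias $\geq q^{-s}$. We assume that $F=\tr P$ has degree $e\geq 2$ over $\mF_p$, and we let $\Omega\in A$ be its leading form. Since $F=\sum_i\sigma^iP$, we have $\sigma\Omega=\Omega$, and every type occurring in $\Omega$ is a rotation of a small type. In particular $e\leq d$.

\begin{lemma}\label{component}
For every small type $\tau$ with $|\tau|=e$, the form $\Omega_\tau$ is a sum of $O_d(s^{(d-1)(e-1)})$ products $GH$, where $G$ and $H$ are homogeneous of non-zero types whose sum is $\tau$.
\end{lemma}

\begin{proof}
Put $c=c(d,s)$. By Proposition \ref{recover}, $F$ is a function of a family of derivatives $\Delta_hF=\tr\Delta_hP$ whose $\mF_p$-span has dimension at most $lc$. These derivatives have degree $<e$ over $\mF_p$. By Lemma \ref{dp}~b), the index is not changed by extending scalars or by changing coordinates. So Proposition \ref{index} gives
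\[
\nu(\Omega)\leq(e-1)(p-1)lc .
\]

We claim that there is a form $\Omega'$ of degree $e$, with the same components of small type as $\Omega$, such that
\begin{equation}\label{window}
\nu(\Omega')\leq 4d(e-1)(p-1)c .
\end{equation}
If $l<2d$ we take $\Omega'=\Omega$. Otherwise put $M=\lfloor l/2d\rfloor\geq l/4d$, and consider the intervals
\[
I_a=\{2da,\dots,2da+d-1\}\subset\mZ/l\mZ,\qquad 0\leq a<M .
\]
Let $\Omega'$ be the sum of the components of $\Omega$ whose type is supported in $I_0$. Every type occurring in $\Omega$ is supported in $d$ consecutive residues, so its support meets at most one $I_a$. Set to zero all the variables $x_{ij}$ with $i\notin\bigcup_aI_a$. This ring homomorphism sends $\Omega$ to $\sum_{a<M}\sigma^{2da}\Omega'$.

By Lemma \ref{dp}~b), each of these $M$ summands has index $\nu(\Omega')$, and their sum has index at most $\nu(\Omega)$. The summands involve disjoint sets of variables, so the product of their last non-zero divided powers is non-zero. By Lemma \ref{dp}~a), the sum therefore has index $M\nu(\Omega')$. This proves \eqref{window}.

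By \eqref{window} and Proposition \ref{strength}, we can write $\Omega'=\sum_{i\leq r}G_iH_i$ with forms $G_i,H_i$ of positive degree and $r=O_d(c^{e-1})$. Taking the component of type $\tau$, we get
\[
\Omega_\tau=\sum_{i\leq r}\ \sum_{\tau'+\tau''=\tau}(G_i)_{\tau'}(H_i)_{\tau''} .
\]
The inner sum has at most $2^e$ terms, and $c=O_d(s^{d-1})$.
\end{proof}

\begin{proposition}\label{step}
There are $r=O_d(s^{(d-1)(e-1)})$ $d$-products $Q_iR_i$ such that the polynomial $P'=P-\sum_{i=1}^rQ_iR_i$ has bias at least $q^{-s-r}$, and $\tr P'$ has degree $<e$ over $\mF_p$.
\end{proposition}

\begin{proof}
In each rotation orbit of types occurring in $\Omega$, choose a small representative $\tau$. Let $S_\tau\subset\Gal(k/\mF_p)$ be its stabilizer. The trace from $k$ to a subfield is surjective, so there is $\theta_\tau\in k$ with $\sum_{g\in S_\tau}g\theta_\tau=1$. Since $g\Omega_\tau=\Omega_{g\tau}$, we obtain
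\[
\Omega=\sum_{g\in\Gal(k/\mF_p)}g\Big(\sum_\tau\theta_\tau\Omega_\tau\Big),
\]
where $\tau$ runs over the representatives.

By Lemma \ref{component}, the inner sum equals $\sum_{i=1}^rG_iH_i$ with $r=O_d(s^{(d-1)(e-1)})$. Here $G_i$ and $H_i$ are non-zero and homogeneous of non-zero types whose sum is small. Regard them as reduced polynomials on $V$. They have positive degree, and $\deg G_i+\deg H_i\leq d$. Each of them lies in $\mcF_{e-1}$. So for all $\bar a,\bar b\in k^r$, the trace of
\[
\Pi_{\bar a,\bar b}=\sum_{i=1}^r(G_i+a_i)(H_i+b_i)
\]
lies in $\mcF_e$ and has class $\Omega$ in $\mcF_e/\mcF_{e-1}$. Thus $\tr(P-\Pi_{\bar a,\bar b})$ has degree $<e$ over $\mF_p$.

It remains to choose $\bar a$ and $\bar b$. For all $y,z\in k$ we have $\mE_{a,b\in k}\,\psi(-(y+a)(z+b))=q^{-1}$. Hence
\[
\mE_{\bar a,\bar b}\,\mE\,\psi(P-\Pi_{\bar a,\bar b})=q^{-r}\,\mE\,\psi(P).
\]
So $b(P-\Pi_{\bar a,\bar b})\geq q^{-r}b(P)$ for some $\bar a,\bar b$.
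\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{step} repeatedly, as long as the trace has degree at least $2$ over $\mF_p$. All the polynomials that arise have degree $\leq d$ over $k$. There is at most one step for each $e=d,d-1,\dots,2$. That step replaces $s$ by $s+r=O_d(s^{(d-1)(e-1)})$. So the total number of $d$-products subtracted is $O_d(s^\rho)$, where
\[
\rho=\prod_{e=2}^d(d-1)(e-1)\leq d^{2d}.
\]
The remaining polynomial $Z$ has non-zero bias, and $\tr Z$ is affine over $\mF_p$. Hence $\tr Z$ is constant. This proves a).

If $q$ is prime, then $Z$ is constant. If $q$ is not prime and $q>(d-1)^2$, then Lemma \ref{as} below shows that $Z$ differs by a constant from $G(G^{p-1}-1)$, where $p\deg G\leq d$. This is either a constant or one more $d$-product, which proves b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
The fiber over $y\in k^L$ has density
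\[
q^{-L}\sum_{a\in k^L}\psi(-a\cdot y)\,\mE\,\psi(a_1P_1+\dots+a_LP_L).
\]
The term $a=0$ contributes $q^{-L}$. By Theorem \ref{main}~b), every other summand has absolute value $<q^{-s}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}

We describe the polynomials of constant trace over fields that are not too small.

\begin{lemma}\label{as}
Suppose that $q$ is not prime and $q>(d-1)^2$. Let $Z:V\to k$ be a polynomial of degree $\leq d$ such that $\tr Z$ is constant. Then $Z=a_0+G^p-G$ for some $a_0\in k$ and some polynomial $G$ with $p\deg G\leq d$.
\end{lemma}

\begin{proof}
Suppose that $Z$ contains a term $ax^{pu}$ with $u\neq 0$, and put $G=a^{1/p}x^u$. Subtracting $G^p-G$ replaces this term by one of lower degree and does not change the trace. The map $G\mapsto G^p-G$ is additive. So we may assume that no non-constant monomial of $Z$ has all its exponents divisible by $p$, and we must show that $Z$ is constant.

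Let $x^u$ be a non-constant monomial of $Z$. It has to cancel in $\tr Z=\sum_{i<l}Z^{p^i}$. Hence $x^u=(x^{u'})^{p^i}$ as functions, for some $0<i<l$ and some non-constant monomial $x^{u'}$ of $Z$. Exchanging $u$ with $u'$ replaces $i$ by $l-i$, so we may assume that $i\leq l/2$. Then $d-1<\sqrt q\leq p^{l-i}$, and therefore
\[
u'_j\leq d\leq p^{l-i}\qquad\text{for all }j.
\]
If $u'_j=p^{l-i}$ for some $j$, then $x^{u'}=x_j^{p^{l-i}}$, which we have excluded. So $p^iu'_j<q$ for all $j$, and the monomial $x^{p^iu'}$ is reduced. Thus $u=p^iu'$, which we have also excluded.
\end{proof}

\end{document}
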